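\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathsf T}
\newcommand{\FL}{\mathcal FL}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
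\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Fractional NLS with white noise initial data]{The cubic NLS with white noise initial data for every dispersion of order greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the renormalized cubic nonlinear Schr\"odinger equation on the circle with dispersion $|\partial_x|^\al$, for either sign of the nonlinearity. For every $\al>2$, which is the whole range where the white noise is subcritical, we prove that the solutions with regularized white noise data converge almost surely, globally in time, and that the limit flow preserves the white noise. In this range the result was known for $\al=4$ and for $\al>5$. Locally in time we also treat data rougher than the white noise by any amount less than $(\al-2)/6$ derivatives. For $\al>3$ we give a deterministic local theory, which allows regularizations that are not Fourier multipliers. The main tool is a Gaussian comparison that bounds multilinear expressions in the Picard iterates through their gradients, without expanding the iterates.
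\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{White noise and the cubic NLS with strong dispersion}
Let $\T=\R/2\pi\Z$ carry the normalized Lebesgue measure, and let $g_n$, $n\in\Z$, be independent standard complex Gaussians. The white noise
\begin{equation}\label{white}
u_0(x)=\sum_{n\in\Z}g_ne^{inx}
\end{equation}
belongs almost surely to $H^s(\T)$ exactly when $s<-\frac12$. Its law $\mu$ has formal density $\exp(-\|u\|_{L^2}^2)$, so it should be invariant under any Hamiltonian flow that conserves the $L^2$-norm. For the KdV equation this is a theorem \cite{QV,Oh}. We consider the question for
\begin{equation}\label{NLS}
i\partial_tu=|\partial_x|^\al u+\ld|u|^2u,\qquad (x,t)\in\T\times\R,\quad \ld\in\R .
\end{equation}
For $\al>2$, smooth data give global smooth solutions, by conservation of mass and energy and the Gagliardo--Nirenberg inequality.

Oh, Tzvetkov and Wang \cite{OTW} solved the problem for $\al=4$. They proved that, after a phase correction, the solutions with mollified white noise data converge to a flow that preserves $\mu$. They remarked that their analysis leaves room for somewhat weaker dispersion, and asked about more general regularizations. Brun, Li, Liu and Zine \cite{BLLZ}, extending \cite{OW}, proved deterministic global well-posedness of the renormalized equation in $H^s(\T)$ for $s\ge(2-\al)/6$. This covers the white noise when $\al>5$, and they left open the range $2<\al\le5$, $\al\neq4$.

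The value $\al=2$ is critical for the probabilistic scaling of \cite{DNY}; see \cite{CO} for smoother Gaussian data. A recent preprint of Deya \cite{De} shows that for $\al=2$ and $\ld>0$ the Galerkin approximations converge to a flow preserving $\mu$. That work rests on complete integrability, which is not available for other $\al$. It does not treat mollified data and gives no uniqueness class.

\subsection{A soft formulation of the main result}
By a \emph{regularization} we mean a sequence of rapidly decreasing functions $\theta_m:\Z\to\C$ such that, for some $C>0$ and $0<\kappa\le 1$,
\begin{equation}\label{reg}
|\theta_m(n)-1|\le C\min(1,|n|/m)^\kappa .
\end{equation}
Mollification by any Schwartz kernel of integral one is an example, and so is the sharp frequency cutoff.

\begin{maintheorem}\label{T1}
Let $\al>2$ and $\ld\in\R$. Given a regularization, let $u^m$ be the solution of \eqref{NLS} with data $\sum_n\theta_m(n)g_ne^{inx}$. Then
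\[
\exp\big(2i\ld t\|u^m(t)\|_{L^2}^2\big)\,u^m(t)
\]
converges almost surely in $H^s(\T)$, for every $s<-\frac12$, locally uniformly in $t\in\R$. The limit does not depend on the regularization, and at each time its law is $\mu$.
\end{maintheorem}

The case $\al=4$ contains Theorem 1 of \cite{OTW}.

\subsection{Renormalized equation}
The phase factor in Theorem \ref{T1} turns \eqref{NLS} into
\begin{equation}\label{RNLS}
i\partial_tu=|\partial_x|^\al u+\ld\NN(u),\qquad \NN(u)=\big(|u|^2-2\|u\|_{L^2}^2\big)u .
\end{equation}
Write $u_n(t)$ for the Fourier coefficients of $u$, and set
\[
\Gamma=\{\bar n=(n_1,n_2,n_3,n_4)\in\Z^4:\ n_1-n_2+n_3=n_4,\ \ n_1\ne n_4,\ n_3\neq n_4\}.
\]
Then
\[
\NN(u)_n=-|u_n|^2u_n+\sum_{\bar n\in\Gamma,\ n_4=n}u_{n_1}\cj{u_{n_2}}u_{n_3}.
\]
Let $\pi_N$ be the projection onto $|n|\le N$. For rough $u$, we define $\NN(u)_n$ as the limit of $\NN(\pi_Nu)_n$ along dyadic $N$, in the sense of distributions in time. If $u_n(0)=z_n$, the \emph{profile} $y=(y_n)$ of $u$ is defined by
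\begin{equation}\label{profile}
u_n(t)=\exp\Big(-it|n|^\al+i\ld\int_0^t|u_n|^2dt'\Big)\big(z_n+y_n(t)\big).
\end{equation}
Since $|u_n|=|z_n+y_n|$, the profile determines $u$.

\subsection{Statements of the well-posedness results}
The spaces $\ell^2Y\subset C_t\ell^2_n$ and $\ell^\infty Y\subset C_t\ell^\infty_n$ below are Fourier restriction norm spaces, defined in Section \ref{S2}. We denote by $y^k$ the $k$th Picard iterate of the equation for the profile.

\begin{maintheorem}[Almost sure local well-posedness]\label{T2}
Let $\al>2$, $0\le\s<\frac{\al-2}6$ and $s<-\frac12-\s$. Let
\begin{equation}\label{data}
u_0=\sum_nz_ne^{inx},\qquad z_n=\rho_ne^{i\phi_n},
\end{equation}
where the $\phi_n$ are independent, uniform on $\T$ and independent of $(\rho_n)$, and where $\sup_n\jb n^{-\s}|\rho_n|$ has finite moments of all orders. There are $k=k(\al,\s)$ and an almost surely positive time $T$ with the following properties.

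\textup{(i)} Almost surely, \eqref{RNLS} has a unique solution $u\in C([-T,T];H^s)$ with data $u_0$ whose profile lies in $y^k+\ell^2Y$.

\textup{(ii)} For each regularization, the solutions of \eqref{RNLS} with data $\sum_n\theta_m(n)z_ne^{inx}$ converge almost surely to $u$ in $C([-T,T];H^s)$.
\end{maintheorem}

The amplitudes $\rho_n$ may be deterministic. The theorem also applies to the Gaussian data $\sum_n g_n\jb n^{-\beta}e^{inx}$ for all $\beta>-\frac{\al-2}6$. For $\al=4$ this is $\beta>-\frac13$, whereas \cite[Theorem 2]{OTW} requires $\beta\ge0$. For every $\al>2$, the Sobolev threshold reached is half a derivative below that of \cite{BLLZ}.

\begin{maintheorem}[Almost sure global well-posedness and invariance]\label{T3}
Let $\al>2$, let $u_0$ be the white noise, and let $0<\s\le\frac{\al-2}{300}$. Then the conclusions of Theorem \ref{T2} hold for every finite $T$, and the convergence holds for every $s<-\frac12$. The maps $\Theta(t):u_0\mapsto u(t)$ preserve $\mu$, and $\Theta(t+t')=\Theta(t)\Theta(t')$ almost surely for all $t,t'$.
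\end{maintheorem}

Let $\FL^{-\s,\infty}$ be the space with norm $\sup_n\jb n^{-\s}|u_n|$. It contains the white noise almost surely when $\s>0$.

\begin{maintheorem}[Deterministic local theory]\label{T4}
Let $\al>3$, $0<\s<\frac{\al-3}6$ and $s<-\frac12-\s$.

\textup{(i)} For every $u_0\in\FL^{-\s,\infty}$ there is $T>0$, depending only on the norm of $u_0$, such that \eqref{RNLS} has a unique solution $u$ on $[-T,T]$ with profile in $\ell^\infty Y$. If smooth functions $u_0^m$ are bounded in $\FL^{-\s,\infty}$ and converge to $u_0$ as distributions, then the corresponding solutions converge to $u$ in $C([-T,T];H^s)$.

\textup{(ii)} For $\mu$-almost every $u_0$, this convergence holds for every such sequence and every finite $T$.
\end{maintheorem}

With $\al=4$, part (ii) answers the question on general regularizations in \cite[Remark 1.1]{OTW}.

\begin{remark}
We do not treat $\al\le2$, where our estimates have no gain. We do not claim that the exponents $\frac{\al-2}6$ and $\frac{\al-3}6$ are optimal. Our global results concern the white noise only; see \cite{FT} for global results with smoother Gaussian data.
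\end{remark}

\subsection{Outline of the argument}
The resonant term $|u_n|^2u_n$ has no smoothing, whatever the value of $\al$. The change of unknown \eqref{profile} removes it exactly. This is a variant of the gauge transforms in \cite{TT,OTW}.

Each Picard iteration then gains about $(\al-2)/2$ derivatives. As $\al\to2$, an unbounded number of iterations is needed to reach an error in $L^2$; see \cite{BOP} for higher order expansions in another setting. Our iterates are not polynomials in the data, and for non-integer $\al$ no divisor bound is available to count resonances.

We therefore keep only two pieces of information on an iterate, besides its size: it respects translations and phase rotations, and its gradient in $\phi$ is a bounded operator into a Fourier restriction norm space. The Maurey--Pisier inequality then lets us replace each random argument of the nonlinearity by an independent standard Gaussian vector \emph{of that space}. What remains is one random tensor, which is estimated using only the convexity of $|n|^\al$. The next iterate again has the two properties, so the argument closes.

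The idea of bounding stochastic objects recursively through their derivatives in the noise comes from the spectral gap approach to regularity structures \cite{LOTT}. The random tensor estimate is due to Deng, Nahmod and Yue \cite{DNY}. Its derivation from the non-commutative Khintchine inequality follows \cite{HP,Ka}.

For global existence we use Bourgain's invariant measure argument \cite{B94,B96}. Since our ansatz is nonlinear, it cannot simply be restarted at later times. We instead compare the flow with one in which the low frequency interactions are switched off, and switch them on one short time step after another.

\subsection{Organization of the paper}
Section \ref{S2} collects notation and tools. Sections \ref{S3} and \ref{S4} prove Theorem \ref{T2} and Theorem \ref{T4}(i), assuming two nonlinear estimates. Section \ref{S5} contains the global results. The nonlinear estimates are proved in Section \ref{S6}, and two probabilistic lemmas in Appendix \ref{SA}.

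\section{Notations and preliminaries}\label{S2}

Put $\g=\al-2$. The map $u\mapsto\cj{u(-x,-t)}$ preserves \eqref{RNLS} and conjugates the Fourier coefficients, so we only consider $t\ge0$. To study an interval $[0,T_0]$, we rescale it to $I=[0,1]$. The dispersion relation becomes $\omega_n=T_0|n|^\al$, and we write $\ld$ again for $T_0\ld$. Constants may depend on $\al,\ld,T_0$ and on the exponents fixed below.

The letters $N,M$ denote dyadic integers. We set $n_{\max}=\max_j|n_j|$ and
\[
\Gamma_N=\{\bar n\in\Gamma:\ N/2<n_{\max}\le N\}.
\]
Fix $0\le\s<\g/6$ and put $A_n=\jb n^\s$. For a sequence $z$, let
\[
K=1+\sup_n|z_n|/A_n,\qquad \omega^z_n=\omega_n-\ld|z_n|^2,\qquad \nu_n=\lfloor\omega_n^z\rfloor .
\]
Set $\Phi^z=\omega^z_{n_1}-\omega^z_{n_2}+\omega^z_{n_3}-\omega^z_{n_4}$, and define $\Phi^\nu$ in the same way from $\nu$.

Let $b=\frac12+\eps$, with $\eps>0$ small. The spaces $L^2$ and $H^\beta$ of functions of time are taken on $I$. Define Hilbert norms by
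\[
\|y\|_{Y_n}^2=\|y\|_{H^b}^2+A_n^2\|y\|_{L^2}^2,\qquad
\|f\|_{Z_n}^2=\min_{f=f'+f''}\big(\|f'\|_{H^{1-b}}^2+A_n^{-2}\|f''\|_{H^1}^2\big).
\]
The minimizing pair $(f',f'')$ is a complex linear function of $f$. Let $Z_n^*$ be the dual of $Z_n$ for the pairing $\int_If\bar g\,dt$. We write $\ell^2Y$, $\ell^\infty Z$, and so on, for the spaces of sequences whose $n$th entry is measured in $Y_n$, $Z_n$. The space $\ell^2_\eta Y$ carries the additional weight $\jb n^\eta$.

Let $\II f(t)=\int_0^tf$. Uniformly in $n$, we have
\begin{equation}\label{lin}
\|Ef\|_{Z_n}\les\|E\|_{H^1}\|f\|_{Z_n},\qquad \|\II(Ef)\|_{Y_n}\les\|E\|_{H^1}\|f\|_{Z_n^*}.
\end{equation}
Indeed, $H^1$ acts boundedly on $H^{1-b}$ and on $H^1$. Moreover $\II$ maps $(H^1)^*$ to $L^2$ and $L^2$ to $H^1$, hence $(H^{1-b})^*$ to $H^b$.

\subsection{Deterministic tools}

\begin{lemma}\label{Lphase}
\textup{(i)} On $\Gamma$ we have $\jb{\Phi^z}\sim\jb{\Phi^\nu}\ges K^{-C}n_{\max}^\g|n_1-n_4||n_3-n_4|$.

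\textup{(ii)} Let $\psi(n)=\nu_n-\nu_{n-\ell}$ with $\ell\ne0$, or $\psi(n)=\nu_n+\nu_{\ell-n}$ with $\ell\in\Z$. For $0<\eps'<1$, uniformly in $\ell$ and $\tau\in\Z$,
\[
\sum_{|n|\le N}\jb{\tau+\psi(n)}^{-1+\eps'}\les K^CN^{\eps'} .
\]
\end{lemma}

\begin{proof}
Put $\ell_j=n_j-n_4$. For $z=0$ we have
\[
|\Phi^0|=T_0\al(\al-1)|\ell_1\ell_3|\int_0^1\!\!\int_0^1|n_4+r\ell_1+r'\ell_3|^\g\,dr\,dr'\ges n_{\max}^\g|\ell_1\ell_3| ,
\]
because $|n_4+r\ell_1+r'\ell_3|$ equals $n_{\max}$ at a corner and is at least $n_{\max}/2$ on the adjacent square of side $1/8$. Also $\Phi^z-\Phi^0=O(K^2n_{\max}^{2\s})$ and $|\Phi^z-\Phi^\nu|\le2$. This gives (i) when $n_{\max}\gg K^{2/(\g-2\s)}$. Otherwise the lower bound in (i) is $O(1)$ for $C$ large.

If $\psi(n)=\psi(n')$ and $n'\notin\{n,\ell-n\}$, then $n,n'$ are the entries $n_1,n_4$ of a point of $\Gamma$ with $\Phi^\nu=0$. By (i), $|n|\les K^C$. Thus $\psi$ takes each integer value $O(K^C)$ times, and (ii) follows.
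\end{proof}

For one Fourier mode, define
\begin{equation}\label{Ea}
E_n=\exp\big(i\ld\II(|z_n+y_n|^2-|z_n|^2)\big),\qquad a_n=E_n\cdot(z_n+y_n).
\end{equation}

\begin{lemma}\label{Lgauge}
As functions of $(z_n/A_n,y_n)\in\C\times Y_n$, the maps $E_n\in H^1$ and $a_n\in Z_n$ are smooth over $\R$. Their derivatives of order at most two are bounded by $C(1+|z_n|/A_n+\|y_n\|_{Y_n})^C$, uniformly in $n$.
\end{lemma}

\begin{proof}
The quadratic map $2\operatorname{Re}(\bar z_ny_n)+|y_n|^2$ is bounded from $\C\times Y_n$ to $L^2$, and the linear map $z_n+y_n$ is bounded from $\C\times Y_n$ to $Z_n$. For real $\vartheta$ we have $\|e^{i\vartheta}\|_{H^1}\les1+\|\vartheta\|_{H^1}$. Now use \eqref{lin} and the algebra property of $H^1$.
\end{proof}

Let $X$ be $\ell^2Y$ or $\ell^\infty Y$. Denote by $X_t$ the space of restrictions to $[0,t]$, with the quotient norm $\|\cdot\|_t$. A map on $X$ is \emph{causal} if it induces a map on each $X_t$.

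\begin{lemma}\label{Lfix}
For $m\in\N\cup\{\infty\}$, let $\GG^m=e^m+\sum_N\cS_N^m$, where $e^m\in X$ and the $\cS^m_N:X\to X$ are causal and vanish at $0$. Assume that, on each ball of $X$,
\begin{itemize}
\item[(H1)] $\sum_N\sup_m\operatorname{Lip}(\cS_N^m)<\infty$;
\item[(H2)] $\|\cS_N^m(v)-\cS_N^m(v')\|_t^2\le C_N\int_0^t\|v-v'\|_{t'}^2\,dt'$, uniformly in $m$ and $t$;
\item[(H3)] $e^m\to e^\infty$, and $\cS_N^m\to\cS_N^\infty$ uniformly for each $N$.
\end{itemize}
Then each $\GG^m$ has at most one fixed point in $X_T$, and $\GG^\infty$ has one for small $T$. Suppose moreover that $v^m\in X_T$ is a fixed point of $\GG^m$ for each finite $m$. Then $\GG^\infty$ has a fixed point $v\in X_T$ if and only if $\liminf\|v^m\|_T<\infty$, and in that case $v^m\to v$.
\end{lemma}

\begin{proof}
Fix $R$, and choose $M$ so that $\sum_{N>M}\cS_N^m$ is $\frac18$-Lipschitz on the ball of radius $6R$ in $X$. Let $\|v\|_T,\|v'\|_T\le R$ and $t\le T$. Extend $v$ and $v'-v$ from $[0,t]$, losing at most a factor $2$ in norm. Causality and (H2) give
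\[
\|\GG^m(v)-\GG^m(v')\|_t\le\tfrac14\|v-v'\|_t+C_R\Big(\int_0^t\|v-v'\|_{t'}^2\,dt'\Big)^{1/2}.
\]
With $R=2\|e^\infty\|+1$ and $T$ small, $\GG^\infty$ is therefore a contraction of the $R$-ball of $X_T$. For any $R$ and $T$, all the $\GG^m$ are $\frac12$-Lipschitz on that ball for the equivalent norm $\|v\|_*=\sup_{t\le T}e^{-\Lambda t}\|v\|_t$, if $\Lambda$ is large. This gives uniqueness.

By (H1) and (H3), $\GG^m\to\GG^\infty$ uniformly on balls. Hence any bounded subsequence of $(v^m)$ is Cauchy for $\|\cdot\|_*$, and its limit is a fixed point of $\GG^\infty$. Conversely, let $v$ be a fixed point of $\GG^\infty$, and take $R=\|v\|_T+1$. For large $m$, the map $\GG^m$ is a contraction of $\{v':\|v'-v\|_*\le e^{-\Lambda}\}$. Its fixed point there is $v^m$, and $\|v^m-v\|_*\le2\|\GG^m(v)-\GG^\infty(v)\|_*\to0$.
\end{proof}

\subsection{Probabilistic estimates}
The next two lemmas are proved in Appendix \ref{SA}. Below, $J$ is a finite set, $\phi$ is uniform on $\T^J$, and $\|\nabla f\|$ is the \emph{operator} norm of the differential of $f$ on the Euclidean space $\R^J$.

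\begin{lemma}[Gaussian comparison]\label{Lcomp}
Let $\mathcal H$ be a real Hilbert space and $B$ a normed space, both of finite dimension. Let $\MM:\mathcal H^d\to B$ be $d$-linear and $f_1,\dots,f_d\in C^1(\T^J;\mathcal H)$. Assume that $\E\,\MM(x_1,\dots,x_d)=0$ whenever $x_j=f_j(\phi)$ for $j$ in a non-empty set and the other $x_j$ are constant. Then, for $p\ge1$ and $q=2^dp$,
\[
\|\MM(f_1,\dots,f_d)\|_{L^p(B)}\le C_d\,\|\MM(\zeta_1,\dots,\zeta_d)\|_{L^q(B)}\prod_{j=1}^d\big\|\,\|\nabla f_j\|\,\big\|_{L^q},
\]
where the $\zeta_j$ are independent standard Gaussian vectors of $\mathcal H$.
\end{lemma}

For a tensor $\sT$ and a partition $(Q,Q')$ of its indices, $\|\sT\|_{Q\to Q'}$ is its norm as an operator from $\ell^2$ in the indices $Q$ to $\ell^2$ in the indices $Q'$. We write $\sT(\zeta_S)$ for the contraction of the indices in $S$ against independent standard complex Gaussian vectors.

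\begin{lemma}\label{Ltensor}
Let $\sT$ be finitely supported, with indices partitioned as $Q\sqcup S\sqcup Q'$, and let $2\le q<\infty$. With constants depending only on $q$ and $|S|$,
\begin{align*}
\big\|\,\|\sT(\zeta_S)\|_{\ell^2}\big\|_{L^q}&\les\|\sT\|_{\ell^2},\\
\big\|\,\|\sT(\zeta_S)\|_{Q\to Q'}\big\|_{L^q}&\les\|\sT\|_{\ell^2}^{2/q}\max_{S'\subset S}\|\sT\|_{Q\cup S'\to Q'\cup(S\setminus S')}^{1-2/q}.
\end{align*}
\end{lemma}

\section{Local theory, Part 1: the Picard iterates}\label{S3}

\subsection{The equation for the profile}
For a set $\DD$ of dyadic integers, consider
\begin{equation}\label{eqD}
i\partial_tu_n=(\omega_n-\ld|u_n|^2)u_n+\ld\sum_{N\in\DD}\ \sum_{\bar n\in\Gamma_N,\,n_4=n}u_{n_1}\cj{u_{n_2}}u_{n_3},\qquad u_n(0)=z_n+h_n.
\end{equation}
When $\DD$ contains all dyadic integers, this is \eqref{RNLS}. Write $u_n=e^{-it\omega_n^z}a_n$, with $a_n$ as in \eqref{Ea}. For $h=0$ this is \eqref{profile}. Set
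\begin{align*}
F_N(f_1,f_2,f_3)_n&=\sum_{\bar n\in\Gamma_N,\,n_4=n}e^{-it\Phi^z}f_{1,n_1}\cj{f_{2,n_2}}f_{3,n_3},\\
\RR_N(y)_n&=-i\ld\,\II\big(\cj{E_n}\,F_N(a,a,a)_n\big).
\end{align*}
The resonant term cancels, and \eqref{eqD} becomes
\begin{equation}\label{eqy}
y=h+\sum_{N\in\DD}\RR_N(y).
\end{equation}
Whenever $y\in\ell^\infty Y$ and this series converges in $\ell^\infty Y$, the two equations are equivalent in the sense of distributions, since multiplication by $E_n^{\pm1}\in H^1$ is continuous on $H^{b-1}$.

The map $\RR_N=\RR_N^z$ is causal, and its input and output involve only the modes $|n|\le N$. It is a sum of $O(N^3)$ primitives of products of bounded functions. Let $P$ denote a quantity of the form $C(1+R)^C$, where $R$ bounds $K$ and the $\ell^\infty Y$-norms of all the arguments involved. Estimating each term separately, we obtain the crude bounds
\begin{align}
\|D^i\RR^z_N(y)-D^i\RR_N^{z'}(y')\|&\le N^CP\Big(\max_{|n|\le N}|z_n-z_n'|+\|y-y'\|_{\ell^\infty Y}\Big),\quad i=0,1,\label{crude1}\\
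|\partial_t\RR_N(y)_n(t)-\partial_t\RR_N(y')_n(t)|&\le N^CP\max_{|j|\le N}\sup_{t'\le t}|y_j(t')-y_j'(t')|,\label{crude2}
\end{align}
and $|\partial_t\RR_N(y)_n|\le N^CP$. Here $D$ is the derivative in $y$, and \eqref{crude1} holds both in $\ell^2Y$ and in $\ell^\infty Y$. Extending a primitive by a constant after time $t$, we see that \eqref{crude2} implies (H2).

\subsection{The nonlinear estimates}
In the rest of this section, $z$ is as in \eqref{data} and $\rho$ is supported in a fixed finite set $J$. The constants depend on the moments of $K$, but not on $J$.

A \emph{field} is a measurable function $f(\rho,\phi)$, of class $C^1$ in $\phi\in\T^J$, with values in $\ell^\infty H$, where $H$ is $Y$, $Z$ or $H^1$. Consider the shifts $\phi_j\mapsto\phi_j+\vartheta+jx$, with $\vartheta,x\in\T$. We call $f$ \emph{covariant} if they multiply $f_n$ by $e^{i(\vartheta+nx)}$, and \emph{invariant} if they leave $f$ unchanged. With $\nabla=\nabla_\phi$, set
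\[
[f]_p=\big\|\,\|f\|_{\ell^\infty H}+\|\nabla f\|_{\R^J\to\ell^2H}\big\|_{L^p(\Omega)} .
\]

\begin{proposition}\label{Prand}
Let $0<\dl<\frac\g2-3\s$, and let $\eps$ be small enough. For each $p<\infty$ there is $q<\infty$ such that, for all covariant $Z$-valued fields $f_j$, the following hold.

\textup{(a)} $\|F_N(f_1,f_2,f_3)\|_{L^p(\Omega;\ell^\infty Z^*)}\les N^{-\dl}\prod_{j=1}^3[f_j]_q$.

\textup{(b)} Let $S\subsetneq\{1,2,3\}$, and insert $f_j$ into the slots $j\in S$ of $F_N$. The norm of the resulting multilinear map $(\ell^2Z)^{3-|S|}\to\ell^2Z^*$ is bounded in $L^p(\Omega)$ by $CN^{-\dl}\prod_{j\in S}[f_j]_q$.
\end{proposition}

The second estimate is deterministic, and holds for any $z$ with $K<\infty$.

\begin{proposition}\label{Pdet}
Let $0<\dl<\frac{\g-1}2-3\s$, and let $\eps$ be small enough. Then
\[
\|F_N(f_1,f_2,f_3)\|_{\ell^\infty Z^*}\les K^CN^{-\dl}\prod_{j=1}^3\|f_j\|_{\ell^\infty Z}.
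\]
\end{proposition}

Both are proved in Section \ref{S6}. From now on $\dl$ is as in Proposition \ref{Prand}, unless stated otherwise.

\begin{lemma}\label{LR}
Let $y,w$ be covariant $Y$-valued fields, with $[y]_q\le C_q$ for all $q<\infty$. Then $\RR_N(y)$ and $D\RR_N(y)w$ are covariant, and for each $p<\infty$:
\begin{itemize}
\item[(i)] $[\RR_N(y)]_p\les N^{-\dl}$;
\item[(ii)] $[D\RR_N(y)w]_p\les N^{-\dl}[w]_q$ for some $q=q(p)$;
\item[(iii)] there is a random variable $\Xi_N$ with $\|\Xi_N\|_{L^p}\les N^{-\dl}$ such that, for all $v\in\ell^2Y$,
\[
\|D\RR_N(y+v)\|_{\ell^2Y\to\ell^2Y}\le\Xi_N\,(1+\|v\|_{\ell^2Y})^C .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $E$ is any invariant $H^1$-valued field and the $f_j$ are covariant, then
\begin{equation}\label{prod}
\big[\II\big(\cj E\,F_N(f_1,f_2,f_3)\big)\big]_p\les N^{-\dl}[E]_q\prod_j[f_j]_q .
\end{equation}
To see this, apply \eqref{lin} and H\"older's inequality. Proposition \ref{Prand}(a) controls the $\ell^\infty Y$-norm and the term in which $\nabla$ falls on $E$. Part (b), with $|S|=2$, controls the terms in which $\nabla$ falls on some $f_j$. Note that $\Phi^z$ does not depend on $\phi$.

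Now let $E,a$ be given by \eqref{Ea}, and let $\dot E,\dot a$ be their derivatives in $y$ in the direction $w$. Then $E,\dot E$ are invariant and $a,\dot a$ are covariant. These maps act mode by mode, so Lemma \ref{Lgauge} gives
\[
[E]_p+[a]_p\les1,\qquad[\dot E]_p+[\dot a]_p\les[w]_{2p}.
\]
For instance, $\|\nabla\dot a\|\le P\big((K+\|\nabla y\|)\|w\|_{\ell^\infty Y}+\|\nabla w\|\big)$. Since
\begin{equation}\label{DR}
D\RR_N(y)w=-i\ld\,\II\Big(\cj{\dot E}F_N(a,a,a)+\cj E\big(F_N(\dot a,a,a)+F_N(a,\dot a,a)+F_N(a,a,\dot a)\big)\Big),
\end{equation}
both (i) and (ii) follow from \eqref{prod}.

For (iii), evaluate \eqref{DR} at $y+v$, with an arbitrary $w\in\ell^2Y$. By Lemma \ref{Lgauge}, $a(y+v)=a(y)+\tilde a$ with $\|\tilde a\|_{\ell^2Z}\le P\|v\|_{\ell^2Y}$, and
\[
\|E\|_{\ell^\infty H^1}\le P,\qquad\|\dot E\|_{\ell^2H^1}+\|\dot a\|_{\ell^2Z}\le P\|w\|_{\ell^2Y}.
\]
Expand in $a(y)$ and $\tilde a$. The term with three factors $a(y)$ is multiplied by $\cj{\dot E}\in\ell^2H^1$, and Proposition \ref{Prand}(a) bounds it. Every other term has an argument in $\ell^2Z$, and part (b) bounds it, with $f_j=a(y)$.
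\end{proof}

\subsection{An approximate solution with error in $L^2$}
Given $\DD$, define
\[
y^0=0,\qquad y^{j+1}=\sum_{N\in\DD}\RR_N(y^j).
\]
These are covariant fields with finitely many non-zero modes. By Lemma \ref{LR}(i) and induction,
\begin{equation}\label{iter}
[y^j]_p\les_{j,p}(\min\DD)^{-\dl}.
\end{equation}
Fix an integer $k\ge1/\dl$, and put $\eta=\dl/4$ and $e=y^{k+1}-y^k$.

\begin{proposition}\label{Perr}
For every $p<\infty$ we have $\|e\|_{L^p(\Omega;\ell^2_\eta Y)}\les(\min\DD)^{-\dl/4}$, uniformly in $J$ and $\DD$.
\end{proposition}

\begin{proof}
Let $\LL_{j,N}=\int_0^1D\RR_N\big(y^{j-1}+r(y^j-y^{j-1})\big)dr$. Then $y^{j+1}-y^j=\sum_{N\in\DD}\LL_{j,N}(y^j-y^{j-1})$, and therefore
\[
e=\sum_{N_0,\dots,N_k\in\DD}\LL_{k,N_k}\cdots\LL_{1,N_1}\RR_{N_0}(0).
\]
In a given term, let $N_j$ be the smallest of the $N_i$, and put $w=\LL_{j,N_j}\cdots\LL_{1,N_1}\RR_{N_0}(0)$. Lemma \ref{LR}(i) and (ii) give $[w]_p\les(N_0\cdots N_j)^{-\dl}$ for all $p$. As $w$ is supported in $|n|\le N_j$, its $\ell^2Y$-norm is at most $CN_j^{1/2}\|w\|_{\ell^\infty Y}$. We bound the remaining operators on $\ell^2Y$ by Lemma \ref{LR}(iii). The whole term is supported in $|n|\le N_k$, so its norm in $L^p(\Omega;\ell^2_\eta Y)$ is
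\[
\les N_k^\eta\,N_j^{1/2}(N_0\cdots N_k)^{-\dl}\le(N_0\cdots N_k)^{-\dl/4}.
\]
Here we used $N_j^{1/2}\le(N_0\cdots N_k)^{1/(2k+2)}$. Summing over the $N_i$ finishes the proof.
\end{proof}

Writing $y=y^k+v$, equation \eqref{eqy} becomes
\begin{equation}\label{eqv}
v=h+e+\sum_{N\in\DD}\cS_N(v),\qquad\cS_N(v)=\RR_N(y^k+v)-\RR_N(y^k).
\end{equation}

\section{Local theory, Part 2: convergence of the approximations}\label{S4}

\subsection{Proof of Theorem \ref{T2}}
Let $z$ be as in \eqref{data}, now without restriction on its support. We treat two approximation schemes together.

\smallskip
\noindent\emph{Regularized data.} Choose a deterministic $L_m\ge m$ so large that the splitting
\[
\theta_mz=z^m+h^m,\qquad z^m=\ind_{|n|\le L_m}\theta_mz,
\]
satisfies $\|h^m\|_{\ell^2Y}\le K/m$. Let $\DD_m$ be the set of all dyadic integers.

\smallskip
\noindent\emph{Galerkin approximation.} For dyadic $m$, let $z^m=\pi_mz$, $h^m=0$ and $\DD_m=\{N\le m\}$.

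\smallskip
In both cases Section \ref{S3} applies to $z^m$, uniformly in $m$, and $|z_n^m-z_n|\les K\jb n^{\s+1}m^{-\kappa}$. We mark the corresponding objects with a superscript $m$, and set $\RR_N^m=0$ for $N\notin\DD_m$. Objects without this superscript are built from $z$, with all dyadic $N$. Lemma \ref{Lfix} is used with $m$ running through the relevant index set.

\smallskip
\noindent\textbf{Step 1: the iterates.} We claim that the recursion $y^{j+1}=\sum_N\RR_N(y^j)$ converges absolutely in $L^p(\Omega;\ell^\infty Y)$, and that
\begin{equation}\label{rate}
\|y^{j,m}-y^j\|_{L^p(\Omega;\ell^\infty Y)}\les m^{-c_j}
\end{equation}
for all $p<\infty$, with $0<c_j\le\kappa$ independent of $p$.

Assume \eqref{rate} for $j$. By \eqref{crude1}, $\RR^m_N(y^{j,m})-\RR_N(y^j)$ is $O(N^Cm^{-c_j})$ in $L^p(\Omega;\ell^\infty Y)$ for $N\le m$. Letting $m\to\infty$ in Lemma \ref{LR}(i), we find that $\RR_N(y^j)$ is $O(N^{-\dl})$ in the same norm. Hence, for all $N$ and $m$, the difference is bounded by
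\begin{equation}\label{interp}
C\min(N^{-\dl},N^Cm^{-c_j})\les N^{-\dl/2}m^{-c_{j+1}} .
\end{equation}
Summing over $N$ proves the claim. In particular, the limits $y^j$ depend only on $z$, and not on the scheme.

\smallskip
\noindent\textbf{Step 2: the hypotheses of Lemma \ref{Lfix}.} By Proposition \ref{Perr} and Fatou's lemma, $e^m$ and $e$ are bounded in $L^p(\Omega;\ell^2_\eta Y)$. Interpolating with \eqref{rate}, we see that $e^m-e$ is $O(m^{-c})$ in $L^p(\Omega;\ell^2Y)$ for all $p$. By the Borel--Cantelli lemma, almost surely, $h^m+e^m\to e$ in $\ell^2Y$ and $y^{k,m}\to y^k$ in $\ell^\infty Y$. Together with \eqref{crude1} and \eqref{crude2}, this gives (H2) and (H3) for \eqref{eqv}, with $X=\ell^2Y$.

For $R\in\N$, let $\Xi_N^m(R)$ be the supremum of $\|D\RR_N^m(y^{k,m}+v)\|_{\ell^2Y\to\ell^2Y}$ over $\|v\|_{\ell^2Y}\le R$. Lemma \ref{LR}(iii), \eqref{crude1} and the argument for \eqref{interp} yield
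\[
\|\Xi_N(R)\|_{L^p}\les N^{-\dl},\qquad\|\Xi^m_N(R)-\Xi_N(R)\|_{L^p}\les N^{-\dl/2}m^{-c}.
\]
Taking $p>1/c$, we obtain $\|\sup_m\Xi_N^m(R)\|_{L^p}\les N^{-\dl/2}$. Thus (H1) holds almost surely.

\smallskip
\noindent\textbf{Step 3: conclusion.} By Lemma \ref{Lfix}, the limit equation \eqref{eqv}, with $h=0$, has a unique solution $v$ on some interval $[0,T]$. Then $y=y^k+v$ solves \eqref{eqy}, and the series converges in $\ell^\infty Y$. This proves (i).

The smooth solution $u^m$ gives a solution $v^m=y^m-y^{k,m}\in\ell^2Y$ of the $m$th equation on all of $I$. By Lemma \ref{Lfix}, $v^m\to v$ on any interval $[0,T]\subset I$ on which $v$ exists. On such an interval each $u_n^m$ converges uniformly to $u_n$, and
\begin{equation}\label{dom}
|u_n^m(t)|\le C(1+|z_n|),
\end{equation}
with a random $C$ independent of $m,n,t$. Dominated convergence proves (ii), and also shows that the Galerkin approximations converge to the same $u$. \qed

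\subsection{Proof of Theorem \ref{T4}(i)}
Take $\dl$ as in Proposition \ref{Pdet}. That proposition, Lemma \ref{Lgauge} and \eqref{DR} give
\begin{equation}\label{detR}
\|\RR_N(y)\|_{\ell^\infty Y}+\|D\RR_N(y)\|_{\ell^\infty Y\to\ell^\infty Y}\le PN^{-\dl}.
\end{equation}
Let $z^m$ be the Fourier coefficients of $u_0^m$. They converge to $z$ for each $n$, and $K$ stays bounded. Apply Lemma \ref{Lfix} with
\[
X=\ell^\infty Y,\qquad e^m=\sum_N\RR_N^{z^m}(0),\qquad\cS_N^m=\RR_N^{z^m}-\RR_N^{z^m}(0).
\]
Its hypotheses follow from \eqref{detR}, \eqref{crude1} and \eqref{crude2}, and the constants that determine the existence time depend only on $K$. We obtain existence and uniqueness, and convergence of the profiles on any interval where the limit solution exists. Since $|u_n^m|\les A_n$, convergence in $H^s$ follows. \qed

\section{Global well-posedness and invariance of the white noise}\label{S5}

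Let $z_n=g_n$ and $0<\s\le\g/300$, and take $\dl=\g/4$. Then $\eta=\g/16\ge17\s$.

\subsection{A uniform bound for the Galerkin approximations}
Let $v^m$ be the remainder in the Galerkin scheme of Section \ref{S4}.

\begin{proposition}\label{Pglob}
There is $C$ such that $\PP\big(\|v^m\|_{\ell^2Y}>M^C\big)\le C/M$ for all dyadic $2\le M<m$.
\end{proposition}

\begin{proof}
We may assume that $M$ is large. On the finite-dimensional space $\pi_mL^2(\T)$, let $\Theta_m(t)$ be the flow of \eqref{eqD} with $\DD=\{N\le m\}$, and let $\widetilde\Theta(t)$ be the flow with $\DD=\{M<N\le m\}$. Both are Hamiltonian and conserve the $L^2$-norm. So they are global, and by Liouville's theorem $\Theta_m(t)$ preserves the law $\mu_m$ of $\pi_mu_0$. Denote by $\tilde y^j$, $\tilde e$ and $\widetilde\cS_N$ the objects of Section \ref{S3} for $\DD=\{M<N\le m\}$.

For $z\in\pi_mL^2$ and $t_0\in I$, let $U^{t_0}(z)$ be the path that starts at $z$, follows $\Theta_m$ until time $t_0$, and follows $\widetilde\Theta$ afterwards.

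\smallskip
\noindent\textbf{Step 1: one short step.} Let $G$ be the set of $z$ such that
\[
K\le M,\qquad\|\tilde y^k\|_{\ell^\infty Y}\le1,\qquad\|\tilde e\|_{\ell^2_\eta Y}\le\tfrac14,
\]
and such that $\sum_{M<N\le m}\widetilde\cS_N$ is $\frac14$-Lipschitz on the unit ball of $\ell^2_\eta Y$. On that ball the Lipschitz constant is at most $C\sum_{N>M}N^\eta\Xi_N$. Hence \eqref{iter}, Proposition \ref{Perr}, Lemma \ref{LR}(iii) and Chebyshev's inequality give $\mu_m(G^c)\le C_pM^{-p}$ for every $p$.

The profile of $U^{t_0}(z)$ is $\tilde y^k+v$, where
\[
v(t)=\tilde e(t)+\sum_{M<N\le m}\widetilde\cS_N(v)(t)+\sum_{N\le M}\RR_N(\tilde y^k+v)\big(\min(t,t_0)\big).
\]
Let $z\in G$. By the crude bounds of Section \ref{S3}, the size and the Lipschitz constant of the last sum on the unit ball of $\ell^2_\eta Y$ are at most $M^Ct_0^{1/2}$. Fix an integer $C_0$ such that this is at most $\frac14$ for $t_0\le t_*:=M^{-C_0}$. Then the right-hand side is a contraction of the unit ball. By uniqueness for ordinary differential equations, the profiles of $U^0(z)$ and $U^{t_*}(z)$ both lie within distance $1$ of $\tilde y^k$ in $\ell^2_\eta Y$.

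\smallskip
\noindent\textbf{Step 2: removing the gauge.} The maps $W_\pm(c)=e^{\pm i\ld\II|c|^2}c$ are mutually inverse on $H^b$, and
\begin{equation}\label{W}
\begin{aligned}
\|W_\pm(c)\|_{H^b}&\les(1+\|c\|_{H^b})^3,\\
\|W_\pm(c)-W_\pm(c')\|_{H^b}&\les(1+\|c\|_{H^b}+\|c'\|_{H^b})^4\|c-c'\|_{H^b}.
\end{aligned}
\end{equation}
A path with profile $y$ satisfies $e^{it\omega_n}u_n=W_+(z_n+y_n)$. Put $\|u\|_{X^r}=\|\jb n^re^{it\omega_n}u_n\|_{\ell^2H^b}$. For the two paths in Step 1 we have $\|z_n+y_n\|_{H^b}\les MA_n$. Therefore, for $z\in G$,
\begin{equation}\label{step}
\|U^{t_*}(z)-U^0(z)\|_{X^{\eta-4\s}}\les M^4,\qquad\|e^{it\omega_n}U^0(z)_n\|_{H^b}\les M^3A_n^3 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: telescoping.} Let $t_j=jt_*$. By invariance, outside a set of $\mu_m$-measure $O(1/M)$ we have $\Theta_m(t_j)z\in G$ for all $0\le j<1/t_*$. Fix such a $z$. The difference $U^{t_{j+1}}(z)-U^{t_j}(z)$ vanishes on $[0,t_j]$. Both flows being autonomous, for $t\ge t_j$ it equals
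\[
\big(U^{t_*}-U^0\big)(\Theta_m(t_j)z)(t-t_j).
\]
Translation to the right with extension by zero is uniformly bounded on $\{f\in H^b:f(0)=0\}$. Summing \eqref{step} over $j$, we get
\[
\|U^1(z)-U^0(z)\|_{X^{\eta-4\s}}\les M^{C_0+4}.
\]
In particular, $\|e^{it\omega_n}U^1(z)_n\|_{H^b}\les M^CA_n^3$. We return to the profiles by applying \eqref{W} to $W_-$. This costs $M^CA_n^{12}$, and passing from $H^b$ to $Y_n$ costs another $A_n$. Since $\eta\ge17\s$, the profile $y^m$ of the Galerkin solution $U^1(z)$ satisfies
\[
\|y^m-\tilde y^k\|_{\ell^2Y}\le M^C .
\]

\smallskip
\noindent\textbf{Step 4: the two families of iterates.} With $d^j=y^{j,m}-\tilde y^j$, we have $d^0=0$ and
\[
d^{j+1}=\sum_{N\le M}\RR_N(y^{j,m})+\sum_{M<N\le m}\int_0^1D\RR_N(\tilde y^j+rd^j)\,d^j\,dr .
\]
Lemma \ref{LR}(i) and (iii) give, by induction, $\|d^j\|_{L^p(\Omega;\ell^2Y)}\les M^{1/2}$ for all $p$. Since $v^m=(y^m-\tilde y^k)-d^k$, the proposition follows from Step 3 and Chebyshev's inequality.
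\end{proof}

\subsection{Proofs of Theorems \ref{T3} and \ref{T1}}
By Proposition \ref{Pglob} and Fatou's lemma, $\liminf_m\|v^m\|_{\ell^2Y}<\infty$ almost surely. Lemma \ref{Lfix}, applied to the Galerkin scheme, shows that the limit equation \eqref{eqv} has a solution on all of $I$. The limit equation is the same for all schemes. So, by Step 3 in Section \ref{S4}, the solutions with regularized data converge on $I$ as well. By \eqref{dom}, the convergence holds in $H^s$ for every $s<-\frac12$. Before rescaling, $I$ was an arbitrary interval $[0,T_0]$. This proves global existence, uniqueness and convergence.

Extend $\Theta_m(t)$ to $H^s$ by the linear flow on the modes $|n|>m$. It is continuous, preserves $\mu$, and converges $\mu$-almost everywhere to $\Theta(t)$. Hence $\Theta(t)$ preserves $\mu$. For the group law, write
\begin{align*}
\Theta_m(t+t')-\Theta(t)\Theta(t')={}&\big(\Theta_m(t)-\Theta_{m_0}(t)\big)\circ\Theta_m(t')+\big(\Theta_{m_0}(t)-\Theta(t)\big)\circ\Theta(t')\\
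&+\Theta_{m_0}(t)\Theta_m(t')-\Theta_{m_0}(t)\Theta(t').
\end{align*}
By invariance, the first two terms are small in probability when $m$ and $m_0$ are large. By continuity of $\Theta_{m_0}(t)$, the second line tends to zero as $m\to\infty$. This proves Theorem \ref{T3}.

Theorem \ref{T1} follows, because its phase factor maps smooth solutions of \eqref{NLS} to those of \eqref{RNLS}. \qed

\subsection{Proof of Theorem \ref{T4}(ii)}
Apply Theorem \ref{T3} with the exponent $\s_0=\min(\s/2,\g/300)$. Almost surely, the profile $y$ solves \eqref{eqy} on $I$ and lies in the space $\ell^\infty Y$ built with $\s_0$. Since $\frac{\g-1}2-3\s_0>\s$, we may use \eqref{detR} for $\s_0$ with $\dl=\s$, provided $\eps$ is small. Only the terms $N\ge|n|$ contribute to $y_n$, so $\|y_n\|_{H^b}\les\jb n^{-\s}$. Thus $y$ also lies in the space $\ell^\infty Y$ built with $\s$. The proof of part (i) now gives convergence on all of $I$, for every sequence $u_0^m$ as in the statement. \qed

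\section{Nonlinear estimates}\label{S6}

We prove Propositions \ref{Prand} and \ref{Pdet}. By duality, both concern the form
\begin{equation}\label{form}
\sum_{\bar n\in\Gamma_N}\int_Ie^{-it\Phi^z}f_{1,n_1}\cj{f_{2,n_2}}f_{3,n_3}\cj{f_{4,n_4}}\,dt,
\end{equation}
where $f_4\in\ell^2Z$ is a test function. For the $\ell^\infty Z^*$ bounds, $f_4$ is supported on a single mode. If one frequency $n_j$ is fixed, a point of $\Gamma_N$ is determined by $\ell_1=n_1-n_4$ and $\ell_3=n_3-n_4$, and $0<|\ell_1|,|\ell_3|\le2N$. So Lemma \ref{Lphase}(i) gives, for $0<\eps'<1$,
\begin{equation}\label{count}
\sup_{j,n}\sum_{\bar n\in\Gamma_N,\ n_j=n}\jb{\Phi^z}^{-1+\eps'}\les K^CN^{-\g+C\eps'}.
\end{equation}

\subsection{Reduction to a tensor}
Split each $f_j=f_j'+f_j''$ as in the definition of $Z_n$. The splitting is complex linear and acts mode by mode, so it preserves covariance. On the modes $|n|\le N$, the $H^1$-norm of $f_j''$ is at most $CN^\s$ times the $Z_n$-norm of $f_j$.

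Consider first the term with four factors $f_j''$. An integration by parts bounds the time integral by $C\jb{\Phi^z}^{-1}\prod_j\|f''_{j,n_j}\|_{H^1}$. By \eqref{count}, this term satisfies the $\ell^\infty$ bounds with constant $K^CN^{4\s-\g+C\eps}$. By Schur's test it satisfies the bound of Proposition \ref{Prand}(b) with the same constant, all but one of the three inputs being measured in $\ell^\infty Z$. This suffices, since $4\s-\g<3\s-\g/2$.

Every other term has at most three factors $f_j''$, which cost $N^{3\s}$ in total when measured in $H^{1-b}$. It therefore remains to prove the two propositions with $Z_n$ replaced by $H^{1-b}$, and with $N^{-\dl}$ replaced by $N^{-\g/2+C\eps}$ and $N^{(1-\g)/2+C\eps}$ respectively.

As $1-b<\frac12$, extension by zero is bounded from $H^{1-b}(I)$ to $H^{1-b}(\R/2\pi\Z)$. Expand
\[
\ind_I(t)\,e^{-it(\omega_n^z-\nu_n)}f_{j,n}(t)=\sum_{\tau\in\Z}\jb\tau^{-\frac12+\eps}x_j(n,\tau)e^{it\tau}.
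\]
Then $\|x_j(n,\cdot)\|_{\ell^2}\les\|f_{j,n}\|_{H^{1-b}}$, and \eqref{form} equals $2\pi\sum\sT\,x_1\bar x_2x_3\bar x_4$. Here $\sT$ is the tensor with four indices $(n_j,\tau_j)$ given by
\[
\sT=\ind_{\bar n\in\Gamma_N}\,\ind_{\tau_1-\tau_2+\tau_3-\tau_4=\Phi^\nu}\prod_{j=1}^4\jb{\tau_j}^{-\frac12+\eps}.
\]
We will use the elementary fact that, for $d\le4$ and $\eps<\frac18$, the $d$-fold convolution of $\jb\tau^{-1+2\eps}$ is $O(\jb\tau^{-1+2d\eps})$.

\begin{lemma}\label{Lflat}
For every partition $(Q,Q')$ of $\{1,2,3,4\}$ into non-empty sets,
\[
\sup_{j,n}\|\sT\ind_{n_j=n}\|_{\ell^2}+\|\sT\|_{Q\to Q'}\les K^CN^{-\g/2+C\eps}.
\]
\end{lemma}

\begin{proof}
Summing over the $\tau_i$ first, we get
\[
\|\sT\ind_{n_j=n}\|_{\ell^2}^2\les\sum_{\bar n\in\Gamma_N,\ n_j=n}\jb{\Phi^\nu}^{-1+8\eps},
\]
and \eqref{count} gives the first bound. If $Q$ or $Q'$ is a singleton $\{j\}$, the operator is block diagonal in $n_j$. We bound each block by its Hilbert--Schmidt norm, which we have just estimated.

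By symmetry, two cases remain. For $Q=\{1,2\}$, put $\ell=n_1-n_2=n_4-n_3\ne0$ and $\psi(n)=\nu_n-\nu_{n-\ell}$. The constraint on the $\tau_j$ reads
\[
\tau_1-\tau_2-\psi(n_1)=\tau_4-\tau_3-\psi(n_4)=:\tau .
\]
For $Q=\{1,3\}$, put $\ell=n_1+n_3=n_2+n_4$ and $\psi(n)=\nu_n+\nu_{\ell-n}$. The constraint reads
\[
\tau_1+\tau_3-\psi(n_1)=\tau_2+\tau_4-\psi(n_4)=:\tau .
\]
In both cases the operator is block diagonal in $(\ell,\tau)$, and $\Phi^\nu=\psi(n_1)-\psi(n_4)$. The squared Hilbert--Schmidt norm of a block is at most
\[
C\sum_{n_1,n_4}\jb{\tau+\psi(n_1)}^{-1+4\eps}\jb{\tau+\psi(n_4)}^{-1+4\eps},
\]
where the sum runs over the pairs that give a point of $\Gamma_N$. In particular $n_1\ne n_4$. One of the two brackets is $\ges\jb{\Phi^\nu}\ges K^{-C}N^\g|n_1-n_4|$. Summing first over the variable in that bracket gives $K^CN^{-\g+C\eps}$. By Lemma \ref{Lphase}(ii), the remaining sum is $O(K^CN^{4\eps})$.
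\end{proof}

\subsection{Proof of Proposition \ref{Prand}}
Condition on $\rho$. Then $\sT$ is deterministic, and the $x_j$ are covariant, with gradients controlled by those of the $f_j$. Restrict $\sT$ to $|\tau_j|\le L$. This does not increase the norms in Lemma \ref{Lflat}, and we let $L\to\infty$ at the end by Fatou's lemma.

Let $\MM$ be the contraction of $\sT$ in the slots $S$, with a complex conjugation in slot $2$. In case (a) we take $S=\{1,2,3\}$, fix $n_4=n$, and let $B$ be $\ell^2$ in the variable $\tau_4$. In case (b), $B$ is the space of operators from $\ell^2$ in the indices $\{1,2,3\}\setminus S$ to $\ell^2$ in the index $4$. Its norm dominates the multilinear norm to be estimated.

We check the hypothesis of Lemma \ref{Lcomp}. Put the fields in a non-empty set of slots $S'\subset S$, and constant vectors in the other slots of $S$. Each entry of the result is a linear combination of products $\prod_{j\in S'}x_j(n_j,\tau_j)$, with the factor $j=2$ conjugated, where $\bar n\in\Gamma$. The shift $\phi_i\mapsto\phi_i+\vartheta+ix$ (here $i\in J$ is an index) preserves the law of $\phi$, and multiplies such a product by the phase with argument
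\[
\sum_{j\in S'}(-1)^{j+1}(\vartheta+n_jx).
\]
This argument vanishes identically only if $S'=\{1,2\}$ and $n_1=n_2$, or $S'=\{2,3\}$ and $n_2=n_3$. Both are excluded on $\Gamma$. So all the means vanish.

Lemma \ref{Lcomp} now replaces the $x_j$, $j\in S$, by independent Gaussian vectors, at the cost of the moments of $\|\nabla f_j\|$. We may assume $p\ge\max(2,1/\eps)$. In case (a), the first bound of Lemma \ref{Ltensor} and Lemma \ref{Lflat} give $K^CN^{-\g/2+C\eps}$ for each $n$. The supremum over $|n|\le N$ costs a factor $N^{1/p}\le N^\eps$. In case (b), the second bound of Lemma \ref{Ltensor} involves only partitions into non-empty sets. Since $\|\sT\|_{\ell^2}\les N^{1/2}\sup_n\|\sT\ind_{n_4=n}\|_{\ell^2}$, Lemma \ref{Lflat} again gives $K^CN^{-\g/2+C\eps}$. Finally, we integrate in $\rho$ using H\"older's inequality and the moments of $K$. \qed

\subsection{Proof of Proposition \ref{Pdet}}
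Fix $n_4$, and assume $\|x_j(n,\cdot)\|_{\ell^2}\le1$ for all $j$ and $n$. On the support of $\sT$, some index $i$ has $|\tau_i|\ge|\Phi^\nu|/4$. We treat each $i$ separately. Group the points $\bar n$ according to the value $r=n_i-n_4$ if $i\ne4$, and $r=n_1-n_4$ if $i=4$. Thus $n_i$ is constant within a group. By the Cauchy--Schwarz inequality, first in the three variables $\tau_j$, $j\neq i$, and then in $\bar n$, one group contributes at most a constant times
\begin{align*}
&\sum_{\bar n}\jb{\Phi^\nu}^{-\frac12+\eps}\Big(\sum_{\tau}|x_i(n_i,\tau)|^2\jb{\tau\pm\Phi^\nu}^{-1+6\eps}\Big)^{1/2}\\
&\qquad\le\Big(\sum_{\bar n}\jb{\Phi^\nu}^{-1+2\eps}\Big)^{1/2}\Big(\sup_\tau\sum_{\bar n}\jb{\tau\pm\Phi^\nu}^{-1+6\eps}\Big)^{1/2}.
\end{align*}
Within a group, $\pm\Phi^\nu$ is a constant plus one of the functions $\psi$ of Lemma \ref{Lphase}(ii), evaluated at a free frequency. So the last factor is $O(K^CN^{C\eps})$. Also, one of $\ell_1$, $\ell_3$, $\ell_1+\ell_3$ equals $r$ throughout the group. Hence, by Lemma \ref{Lphase}(i), the first factor is $O(K^CN^{-\g/2+C\eps}\jb r^{-1/2})$. Summing over $|r|\le2N$ gives $K^CN^{(1-\g)/2+C\eps}$, as required. \qed

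\appendix
\section{Further probabilistic estimates}\label{SA}

\subsection{Proof of Lemma \ref{Lcomp}}
We use the Maurey--Pisier inequality \cite[Theorem 2.2]{P86}. It states that if $G:\R^J\to B$ is Lipschitz and $C^1$, and $\xi,\xi'$ are independent standard Gaussian vectors of $\R^J$, then for $p\ge1$
\[
\|G(\xi)-\E G(\xi)\|_{L^p(B)}\le\frac\pi2\|\nabla G(\xi)\xi'\|_{L^p(B)}.
\]
Realize $\phi_i$ as $2\pi$ times the Gaussian distribution function of $\xi_i$. This is a smooth Lipschitz function of $\xi_i$. Take $G=\MM(f_1,\dots,f_d)$, which has mean zero. Then
\[
\|G\|_{L^p(B)}\le\frac\pi2\sum_j\|\MM(f_1,\dots,V_j\xi',\dots,f_d)\|_{L^p(B)},
\]
where $V_j=V_j(\xi):\R^J\to\mathcal H$ is linear and $\|V_j\|\le C\|\nabla f_j\|$.

If $\|V\|\le1$, a standard Gaussian vector $\zeta$ of $\mathcal H$ has the law of $V\xi'+(1-VV^*)^{1/2}\zeta'$, where $\zeta'$ is an independent copy of $\zeta$. By Jensen's inequality, $\E\|AV\xi'\|^p\le\E\|A\zeta\|^p$ for every linear map $A:\mathcal H\to B$. We apply this for fixed $\xi$ to $V_j/\|V_j\|$, and then use H\"older's inequality:
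\[
\|G\|_{L^p(B)}\le C\sum_j\big\|\,\|\nabla f_j\|\,\big\|_{L^{2p}}\,\|\MM(f_1,\dots,\zeta_j,\dots,f_d)\|_{L^{2p}(B)}.
\]
For fixed $\zeta_j$, the $(d-1)$-linear map on the right satisfies the hypothesis of the lemma. Induction on $d$ completes the proof. \qed

\subsection{Proof of Lemma \ref{Ltensor}}
For vectors $x_i$ in a Hilbert space and independent standard Gaussians $\xi_i$, the $L^q$-norm of $\sum_i\xi_ix_i$ is at most $C_q(\sum_i\|x_i\|^2)^{1/2}$. Applying this to one index of $S$ at a time gives the first bound.

For the second, let $\mathfrak S_q$ denote the Schatten class. The non-commutative Khintchine inequality \cite{LP}, \cite[Section 9.8]{P03} states that, for matrices $M_i$ and $2\le q<\infty$,
\[
\Big(\E\Big\|\sum_i\xi_iM_i\Big\|_{\mathfrak S_q}^q\Big)^{1/q}\le C_q\max\Big(\Big\|\Big(\sum_iM_iM_i^*\Big)^{1/2}\Big\|_{\mathfrak S_q},\ \Big\|\Big(\sum_iM_i^*M_i\Big)^{1/2}\Big\|_{\mathfrak S_q}\Big).
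\]
The two terms on the right are the $\mathfrak S_q$-norms of the matrices obtained by adjoining $i$ to the column index or to the row index. Apply the inequality to one index of $S$ at a time. This bounds the $L^q(\Omega;\mathfrak S_q)$-norm of $\sT(\zeta_S)$ by a constant times the largest $\mathfrak S_q$-norm of $\sT$ as an operator $Q\cup S'\to Q'\cup(S\setminus S')$. To conclude, use $\|M\|\le\|M\|_{\mathfrak S_q}\le\|M\|_{\mathfrak S_2}^{2/q}\|M\|^{1-2/q}$. \qed

\end{document}
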